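# On linear-cost solvers and optimal complexity of adaptive FEM for obstacle problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Optimal complexity of adaptive finite element methods (AFEMs) requires a solver that contracts uniformly at linear cost per step. For obstacle problems, the known multigrid bounds deteriorate under refinement, and the best graph algorithms lose logarithmic factors. We construct a deterministic solver that reduces the energy error by a fixed factor in $\mathcal O(N)$ operations, where $N$ is the number of vertices. It applies to lowest-order elements on every shape-regular simplicial mesh in every dimension $d\ge2$. It needs no mesh hierarchy, and its constants are independent of the obstacle, the contact set, and the initial guess. Combined with the summability criterion of Bringmann, Feischl, Miraçi, Praetorius, and Streitberger, it yields an AFEM for the obstacle problem with full R-linear convergence and optimal rates with respect to the total computational cost.

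**Keywords:** obstacle problem, multilevel solver, adaptive finite element method, full linear convergence, optimal complexity

## 1. Introduction

The theory of AFEM first established optimal rates with respect to the number of elements [BDD04, Ste07, CKNS08, CFPP14]. Later work analyzes the loop

$$\texttt{solve \& estimate}\ \longrightarrow\ \texttt{mark}\ \longrightarrow\ \texttt{refine}$$

with an iterative solver and counts all operations [GHPS21, HPW21]. The work [BFMPS] derives full R-linear convergence from estimator properties, a relaxed quasi-orthogonality, and uniform contraction of the solver. If each solver step has linear cost, rates with respect to mesh size and total cost then coincide. See [FHMP26] for a recent extension to GMRES.

As [BFMPS] points out, little is known about optimal cost outside the class of strongly monotone and Lipschitz continuous operators. The basic nonsmooth example is the obstacle problem, which minimizes an energy $E$ under a constraint $v\ge\chi$. For affine obstacles and exact discrete solutions, AFEM converges linearly [BCH07, PP13] and at optimal rates [CH15]. What is missing is a solver $\Psi$ of cost $\mathcal O(N)$ such that

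$$E(\Psi(v))-E(u_H^\star)\le q_{\rm alg}\,\big[E(v)-E(u_H^\star)\big]\tag{1}$$

for all feasible $v$, where $u_H^\star$ is the discrete minimizer and $q_{\rm alg}<1$ is independent of the mesh.

This question goes back to the first multigrid methods for variational inequalities [BC83, Man84]. To our knowledge, it has remained open even on uniform meshes. Monotone multigrid converges globally, and [Kor94] bounds its asymptotic rate. In the global estimates of [Tai03, Bad14], the lower bound for $1-q_{\rm alg}$ decays polynomially in the number of levels for $d=2$. For $d=3$, these techniques lose an exponential factor; see the survey [GK09]. In theoretical computer science, Chen, Peng, and Wang [CPW21] gave a randomized algorithm for sign-constrained graph Laplacian problems whose cost is linear up to a polylogarithmic factor.

This paper proves (1) at cost $\mathcal O(N)$ and deduces optimal complexity of AFEM. The outline of the solver is taken from [CPW21]: precondition by a small graph with attached trees, eliminate the trees, simplify the resulting scalar functions, and recurse within an accelerated iteration. That work builds on [ST14, Mad10], and the recursion resembles the multilevel iteration of [AV89].

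Two new ingredients remove all logarithms. First, we construct a chain of preconditioners on a tree of shifted cubes, in which the size decreases faster than the square root of the condition number grows. Second, we exploit that the scalar functions produced by an obstacle have *monotone second derivatives*. Together with a Hardy inequality on trees, this lets us represent them by $\mathcal O(j+1)$ pieces on average at recursion depth $j$, independently of $N$.

Section 2 states the main result. Section 3 constructs the preconditioners, and Section 4 the solver. Section 5 proves full R-linear convergence and optimal complexity of AFEM. Appendix A proves two auxiliary lemmas. We write $A\lesssim B$ for $A\le CB$ with a constant as in the respective theorem, and $A\simeq B$ if both $A\lesssim B$ and $B\lesssim A$.

## 2. Discrete obstacle problems

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain, and let $\|\cdot\|$ be the $L^2(\Omega)$ norm. Let $\mathcal T_H$ be a conforming simplicial triangulation with vertices $\mathcal V$ and edges $\mathcal E$, and set $N:=\#\mathcal V$. Let $\Gamma\subseteq\partial\Omega$ be a nonempty union of boundary faces. The space $\mathcal X_H$ consists of the continuous piecewise affine functions that vanish on $\Gamma$, and $\psi_z$ denotes the hat function of $z$. Given $\chi_z\in[-\infty,\infty)$, define

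$$\mathcal K_H:=\{v\in\mathcal X_H:\ v(z)\ge\chi_z\text{ for all }z\in\mathcal V\setminus\Gamma\}.$$

Let $E:\mathcal X_H\to\mathbb R$ be differentiable and suppose that, with $0<\alpha\le L$,

$$\frac\alpha2\|\nabla w\|^2\le E(v+w)-E(v)-E'(v)w\le\frac L2\|\nabla w\|^2\quad\text{for all }v,w\in\mathcal X_H.\tag{2}$$

This covers symmetric linear problems and the quasilinear energies of [BFMPS]. Let $u_H^\star$ minimize $E$ over $\mathcal K_H$.

Memory accesses and elementary operations on real numbers, including powers, logarithms, and integer parts, have unit cost. We suppose that $(E'(v)\psi_z)_z$ can be evaluated in $\mathcal O(N)$ operations.

**Theorem 1 (uniform contraction at linear cost).** *There is a deterministic algorithm $\Psi:\mathcal K_H\to\mathcal K_H$ that satisfies* (1) *for all $v\in\mathcal K_H$ and needs at most $C_{\rm alg}N$ operations, including its setup. The constants $0<q_{\rm alg}<1$ and $C_{\rm alg}$ depend only on $\Omega$, $\Gamma$, $\alpha$, $L$, and the shape regularity of $\mathcal T_H$.*

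**Remark 2.** Relative accuracy $\varepsilon$ thus costs $\mathcal O(N\log(1/\varepsilon))$. No angle condition, strict complementarity, or regularity of the free boundary is required. Linear systems are included by $\chi_z=-\infty$. For these, linear cost without a mesh hierarchy is known for planar graphs [KM07], while the auxiliary-grid method of [GWX16] is optimal up to logarithms. Theorem 1 is a complexity result: its constants are large, and we make no claim about practical performance.

## 3. A hierarchy of quadratic forms

For $z\in\mathcal V$, let $h_z$ be the smallest power of two that bounds the lengths of all edges at $z$. For $e=[z,z']\in\mathcal E$, set $h_e:=\max\{h_z,h_{z'}\}$. Shape regularity gives $h_z\simeq h_e\simeq|e|$ and

$$\|\nabla w\|^2\simeq\sum_{e=[z,z']}h_e^{d-2}\,|w(z)-w(z')|^2\quad\text{for all }w\in\mathcal X_H.\tag{3}$$

We use a rooted tree $\mathcal S$ whose nodes are cubes $Q$ of side length $H_Q$. The children of a node are some of its $2^d$ dyadic subcubes. Each $Q$ is joined to its parent $Q^+$ by a *resistance* $r_Q\ge H_Q^{2-d}$. The parent of the root is a *ground* node, at which all vectors vanish. Let $\varrho(Q)$ be the sum of the resistances between $Q$ and the ground. The *form* of a graph is the sum of $(x_Q-x_{Q'})^2/r$ over its edges $QQ'$ with resistance $r$.

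Suppose that $V_j\subseteq\mathcal S$ contains the root and is closed under lowest common ancestors. Joining each node of $V_j$ to its nearest ancestor in $V_j$, and adding the resistances in between, gives a tree $\mathcal S_j$. It keeps the ground edge, and we denote its form by $S_j$. Its nodes have at most $2^d$ children, its edges correspond to edge-disjoint paths in $\mathcal S$, and $\varrho$ is unchanged.

**Proposition 3 (hierarchy).** *There is such a tree $\mathcal S$ that contains, for each $z\in\mathcal V$, a cube $Q_z\ni z$ of side $h_z$. For each sufficiently large $p\in\mathbb N$, there are*

- *sets $\mathcal S=V_0\supseteq\dots\supseteq V_J=\{\text{root}\}$ as above,*
- *graph forms $B_j\ge S_j$ on $\mathbb R^{V_j}$,*
- *spanning subforests of $\mathcal S_j$ with forms $W_j$, each of whose trees has $\mathcal O(2^p)$ nodes and exactly one node in $V_{j+1}$,*

*such that the following holds with $N_j:=N\,(4/7)^{jp}$.*

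**(H1)** $\ \|\nabla w\|^2\simeq\min_x\big[B_0(x)+\sum_{z\in\mathcal V}h_z^{d-2}(w(z)-x_{Q_z})^2\big]$ *for all $w\in\mathcal X_H$.*

**(H2)** $\ B_j\le\sigma\,(W_j+B_{j+1})\le\kappa B_j$*, where $\sigma\ge1$ and $\kappa\le Cp^2(9/4)^p$ are independent of $j$ and $N$, and $C$ is independent of $p$.*

**(H3)** *The graph of $B_j$ has $\mathcal O(N_j)$ nodes and edges.*

**(H4)** $\ \sum_Qr_Q\lesssim N$ *if $d=2$, and* $\sum_QH_Q^{d-2}\varrho(Q)\lesssim N$ *if $d\ge3$.*

*The construction costs $\mathcal O(N)$. This constant and the one in* (H3) *may depend on $p$.*

**Proof.** The proof has six steps.

**Step 1 (grids that cut few edges).** This is a deterministic variant of the shifted dissection in [Aro98]. Start from a grid of half-open cubes of side $\min_zh_z$. Pass from side $H$ to $2H$ by deleting every second hyperplane in each coordinate direction. There are two choices per direction.

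Call a pair $(e,i)\in\mathcal E\times\{1,\dots,d\}$ *cut* at a scale $H\ge h_e$ if the $i$-th coordinates of the endpoints of $e$ lie in different grid intervals. Since $|e|\le H$, exactly one hyperplane separates them. Give the pair the weight $(19/10)^{\log_2(H/h_e)}$. In each direction, keep the family of hyperplanes that carries less weight. The total weight $Z_H$ of the cut pairs then satisfies

$$Z_{2H}\le\tfrac{19}{20}Z_H+d\,\#\{e:h_e=2H\},\qquad\text{hence}\qquad\sum_HZ_H\le20\,d\,\#\mathcal E.\tag{4}$$

Stop when $H\ge\max_zh_z$ and no pair is cut. Since the mesh is connected and neighboring $h_z$ are comparable, only $\mathcal O(N)$ scales occur. By (4), the cost is $\mathcal O(N)$.

**Step 2 (the tree).** Let $Q_z$ be the grid cube of side $h_z$ containing $z$. The root is the smallest grid cube containing all $Q_z$, and $\mathcal S$ consists of the $Q_z$ and their ancestors up to the root.

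For $e=[z,z']$, let $Q_e$ be the lowest common ancestor of $Q_z$ and $Q_{z'}$. Let $m(e)$ be the larger of their two distances to $Q_e$. If $Q_e$ has side $2^nh_e$ with $n\ge1$, then some $(e,i)$ is cut at scale $2^{n-1}h_e$. Hence, (4) gives

$$\sum_e(19/10)^{m(e)}\lesssim N.\tag{5}$$

The paths between $Q_z$ and $Q_{z'}$ cover $\mathcal S$. Thus $\#\mathcal S\lesssim N$, and $\mathcal S$ is built in $\mathcal O(N)$ operations by following these paths along a spanning tree of the mesh.

Let $Q^i_{e,z}$ be the $i$-th ancestor of $Q_z$ if it lies below $Q_e$, and $Q^i_{e,z}:=Q_e$ otherwise. If $Q=Q^i_{e,z}\ne Q_e$, then $h_z=2^{-i}H_Q$, and either $z'\notin Q$ or $h_{z'}>H_Q$. In both cases, $\operatorname{dist}(z,\partial Q)\lesssim h_z$. Comparing volumes, we obtain

$$\#\{(e,z):\ Q=Q^i_{e,z}\ne Q_e\}\lesssim2^{i(d-1)}\quad\text{for all }Q\in\mathcal S,\ i\ge0.\tag{6}$$

**Step 3 (resistances).** With $\delta:=1/(20(d+1))$, define

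$$\gamma_Q:=\sum_{Q'\in\mathcal S,\ Q'\subseteq Q}(H_{Q'}/H_Q)^{d-1}\ge1,\qquad r_Q:=H_Q^{2-d}\gamma_Q^\delta.$$

One pass from the leaves computes all $\gamma_Q$, and $\sum_Q\gamma_Q\le2\,\#\mathcal S$. This proves (H4) for $d=2$.

For $d\ge3$, let $Q^{(i)}$ be the $i$-th ancestor of $Q$, and set $\bar\gamma_Q:=\sum_i2^{-(d+1)i}\gamma_{Q^{(i)}}$. Then $\sum_Q\bar\gamma_Q\le2\sum_Q\gamma_Q$, and (H4) follows from

$$H_Q^{d-2}\varrho(Q)=\sum_i2^{-i(d-2)}\gamma_{Q^{(i)}}^\delta\lesssim\bar\gamma_Q^{\,\delta}\le\bar\gamma_Q.$$

Next, let $\gamma_Q\le2^{n-1}$ with $n\ge1$. The nodes $n$ levels below $Q$ number at most $\gamma_Q2^{n(d-1)}$, so they leave at least half of $Q$ uncovered. For fixed $n$, a point lies in the uncovered part of at most $n$ nodes. Grouping the nodes by the size of $\gamma_Q$ yields the Carleson condition

$$\sum_{Q\subseteq P}|Q|\,\gamma_Q^{-\delta}\lesssim\sum_{n\ge1}n\,2^{-\delta n}|P|\lesssim|P|\quad\text{for all }P\in\mathcal S.\tag{7}$$

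**Step 4 (moving mesh edges up the tree).** Let $\gamma(e)$ be the largest $\gamma_Q$ among the cubes $Q=Q^i_{e,z}\ne Q_e$, or $1$ if there are none. With $\beta:=4/9$, let $D(e)\ge0$ be the smallest integer with $\beta^{D(e)}\le\gamma(e)^{-\delta}$. For $t\in\mathbb N_0$, define

$$i_t(e):=\min\{m(e),(t-D(e))_+\},\qquad R_t(x):=\beta^t\sum_{e=[z,z']}h_e^{d-2}\Big(x_{Q^{i_t(e)}_{e,z}}-x_{Q^{i_t(e)}_{e,z'}}\Big)^2.$$

Thus the edge $e$ waits for $D(e)$ steps, then rises by one level per step, and disappears at $Q_e$. Call $e$ *active* at time $t$ if $i_t(e)<m(e)$. Let $\mathcal P_t$ consist of all $Q^i_{e,z}$ with $e$ active and $i\ge i_t(e)$. These sets decrease with $t$.

By (6), $\sum_e2^{-dm(e)}\gamma(e)\lesssim N+\sum_Q\gamma_Q\lesssim N$. Moreover, $(9/5)^{D(e)}\le\beta^{-D(e)}\lesssim\gamma(e)^\delta$, and the choice of $\delta$ ensures $2^{d\delta}\cdot9/5\le(19/10)^{1-\delta}$. The Hölder inequality and (5) give

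$$\sum_e(9/5)^{D(e)+m(e)}\lesssim\sum_e\big[2^{-dm(e)}\gamma(e)\big]^\delta\big[(19/10)^{m(e)}\big]^{1-\delta}\lesssim N.$$

Active edges satisfy $D(e)+m(e)>t$. Since $7/4<9/5$, it follows that

$$\#\mathcal P_t\le2\sum_{e\text{ active}}(m(e)+1)\lesssim N\,(4/7)^t.\tag{8}$$

Let $S^{(t)}$ be the form of those edges of $\mathcal S$ that join two nodes of $\mathcal P_t$. For a fixed $e$, the differences appearing in $R_t$ and $R_{t+p}$ deviate by at most $2p$ increments $x_Q-x_{Q^+}$. Here, $Q=Q^i_{e,z}\neq Q_e$ with $i_t(e)\le i<i_{t+p}(e)$. For these indices, $D(e)+i<t+p$, and hence $\beta^{t+p}\le\beta^i\gamma_Q^{-\delta}$. By (6) and $2\beta<1$, the weights $\beta^{t+p}h_e^{d-2}$ associated with a fixed $Q$ sum to at most a constant times

$$\sum_{i\ge0}2^{i(d-1)}(2^{-i}H_Q)^{d-2}\beta^i\gamma_Q^{-\delta}\lesssim1/r_Q.$$

The Cauchy–Schwarz inequality therefore proves, with constants independent of $p$,

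$$R_{t+p}\lesssim R_t+p\,S^{(t)}\qquad\text{and}\qquad R_t\lesssim\beta^{-p}\big(R_{t+p}+p\,S^{(t)}\big).\tag{9}$$

**Step 5 (the sets $V_j$, and proof of (H2)–(H3)).** Let $K:=2^p$. Traverse $\mathcal S_j$ from the leaves. Whenever the remaining subtree of a node has at least $K$ nodes, select that node and discard the subtree. Add $\mathcal P_{jp}$ and the root to the selected nodes. Let $V_{j+1}$ be the closure of this set under lowest common ancestors. Then

$$\#V_{j+1}\le2\,\big(\#V_j/K+\#\mathcal P_{jp}+1\big).$$

For large $p$, (8) gives $\#V_j\lesssim N_j+1$. Once $N_j$ is below a fixed constant, $\mathcal P_{jp}$ is empty, and only the root remains after boundedly many further steps. Hence, $N_J\gtrsim1$. With

$$B_j:=S_j+R_{jp},$$

this proves (H3). Level $j$ is constructed in $\mathcal O(N_j)$ operations.

Each component of $\mathcal S_j\setminus V_{j+1}$ has fewer than $K$ nodes and at most two neighbors in $V_{j+1}$. Each edge of $\mathcal S_{j+1}$ corresponds to a path of at most $K$ edges of $\mathcal S_j$. As in [Mad10], delete one edge of largest resistance from each such path. The remaining edges form the required forest, with form $W_j$.

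The Cauchy–Schwarz inequality gives $S_{j+1}\le S_j$. For the converse direction, consider a path of total resistance $r$. Its deleted edge has resistance at least $r/K$. The endpoints of that edge are joined by the other path edges and the edge of $\mathcal S_{j+1}$, with total resistance at most $2r$. Therefore,

$$W_j+S_{j+1}\le2S_j\qquad\text{and}\qquad S_j\le(2K+1)(W_j+S_{j+1}).$$

Since $\mathcal P_{jp}\subseteq V_{j+1}$, both $S_j$ and $S_{j+1}$ dominate $S^{(jp)}$. With (9) and $K\le\beta^{-p}$, we obtain

$$W_j+B_{j+1}\lesssim p\,B_j\qquad\text{and}\qquad B_j\lesssim p\,\beta^{-p}(W_j+B_{j+1}).$$

This is (H2).

**Step 6 (proof of (H1)).** Since $R_0(x)=\sum_eh_e^{d-2}(x_{Q_z}-x_{Q_{z'}})^2$, the bound "$\lesssim$" follows from (3).

Conversely, extend $w$ so that $\|w\|_{H^1(\mathbb R^d)}\lesssim\|\nabla w\|$. Write $\langle\cdot\rangle_Q$ for the mean over $Q$, and set $x_Q:=\langle w\rangle_Q$ and $g:=|\nabla w|$. The $L^1$ Poincaré inequality on a ball around $z$ gives $|w(z)-x_{Q_z}|\lesssim h_z\inf_TMg$ for every element $T\ni z$, where $M$ is the Hardy–Littlewood maximal operator. Its $L^2$ boundedness controls the sum over $z$ in (H1). By (3), it also controls $R_0(x)$.

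The ground edge contributes at most $H_{\rm root}^{-2}\|w\|_{L^2(\mathbb R^d)}^2\lesssim\|\nabla w\|^2$. For all other edges of $\mathcal S$, the Poincaré inequality gives

$$(x_Q-x_{Q^+})^2/r_Q\lesssim|Q|\,\gamma_Q^{-\delta}\,\langle g\rangle_{Q^+}^2.$$

The dyadic Carleson embedding theorem states that $\sum_Pa_P\langle g\rangle_P^2\le4C\|g\|_{L^2}^2$ whenever $a_P\ge0$ and $\sum_{P'\subseteq P}a_{P'}\le C|P|$ for all $P$. By (7), it yields $S_0(x)\lesssim\|\nabla w\|^2$. ∎

## 4. A contractive solver of linear cost

Call a function *admissible* if it has the form

$$\varphi(t)=a+bt+\frac{c_0}2t^2+\sum_{i=1}^n\frac{c_i}2(t_i-t)_+^2\qquad\text{with }c_0\ge0,\ c_i>0.$$

Equivalently, $\varphi\in C^1(\mathbb R)$ and $\varphi''$ is a nonnegative, nonincreasing step function. We call the last $n$ terms *springs* of *stiffness* $c_i$ and store them sorted by $t_i$. A *level-$j$ problem* is a function

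$$F(x)=\tfrac12B_j(x)+\sum_{Q\in V_j}\varphi_Q(x_Q)\qquad\text{with admissible }\varphi_Q.$$

Admissibility is preserved by sums, shifts, and positive multiples. It is also preserved by eliminating a leaf attached through a resistance $r$. Indeed,

$$\widehat\varphi(t):=\min_y\Big[\varphi(y)+\frac{(y-t)^2}{2r}\Big]\quad\text{satisfies}\quad\widehat\varphi''(t)=\frac{\varphi''(y)}{1+r\varphi''(y)},\quad\text{where }t=y+r\varphi'(y).\tag{10}$$

The number of springs is unchanged, and $\widehat\varphi$ is computed in linear time.

Following [CPW21], for convex functions with $F(0)=G(0)=0$ and $\nu\ge1$, we write $F\sim_\nu G$ if

$$\nu F(x/\nu)\le G(x)\quad\text{and}\quad\nu G(x/\nu)\le F(x)\quad\text{for all }x.$$

This relation persists if $\nu$ is increased and is compatible with sums. Moreover, $F\sim_\nu G\sim_{\nu'}G'$ implies $F\sim_{\nu\nu'}G'$. Since $\min G\le\nu^{-1}\min F$, it holds that

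$$F\sim_\nu G\ \text{ and }\ G(x)\le\tfrac12\min G\quad\Longrightarrow\quad F(x/\nu)\le\frac1{2\nu^2}\min F.\tag{11}$$

The next two lemmas reduce the number of springs. The *class* of $c\ge0$ is $\lfloor\log_2c\rfloor\in\mathbb Z\cup\{-\infty\}$.

**Lemma 4 (thinning).** *For admissible $\varphi$ with $\varphi(0)=0$, one can compute in linear time an admissible $\widetilde\varphi\sim_2\varphi$ with no more springs than $\varphi$. The positive values of $\widetilde\varphi''$ lie between the smallest and largest positive values of $\varphi''$. Each class contains at most two of them.*

**Proof.** By monotonicity, each class of values of $\varphi''$ is attained on an interval. Split the interval containing $0$ at $0$. Replace $\varphi''$ by its mean on each bounded interval, and by its limit at infinity on each unbounded one. Keep $\varphi(0)$ and $\varphi'(0)$.

It only remains to show $\widetilde\varphi\sim_2\varphi$. The first derivatives agree at all finite endpoints. Let $t>0$ lie in an interval with left endpoint $t_0\ge0$. The second derivatives differ there by at most a factor $2$. Hence, $\widetilde\varphi'(t)=\varphi'(t')$ for some $t'$ with $(t-t_0)/2\le t'-t_0\le2(t-t_0)$. This shows $\varphi'(t/2)\le\widetilde\varphi'(t)\le\varphi'(2t)$. For $t<0$, the reverse inequalities hold. Integration proves the claim. ∎

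Thinning suffices for $d=2$. For $d\ge3$, the stiffnesses scale with the local mesh size and can occupy many classes. With $K=2^p$ and a small absolute constant $\varepsilon_0>0$, call a spring of stiffness $c$ at $Q$ *weak* if $c\,\varrho(Q)\le\varepsilon_0/K$.

**Lemma 5 (merging weak springs).** *Let $F$ be a level-$j$ problem with $F(0)=0$ and $P\lesssim N$ springs. There is a level-$j$ problem $\widetilde F\sim_4F$ in which the weak springs are replaced by at most $(p+2)P/K$ springs. At each node, the number of springs and $\max\varphi_Q''$ grow at most by the factor $2K$. The cost is $\mathcal O(\#V_j+P)$, plus that of sorting the springs at each node.*

**Proof.** Subtract from each weak spring its tangent at $0$, and leave the tangent at the node. The remainder $\phi$ is convex, with $0\le\phi(t)\le ct^2/2$.

Move all remainders with $c\,\varrho(Q)\le1/(4P)$ to the ground, where they vanish. Sort the other remainders by the class of $c$. Within each class, list them in depth-first order of $\mathcal S_j$ and form consecutive groups of $K$. Move each full group to the node of its first member, and the incomplete group to the ground. The relevant classes lie in a fixed range of length $\mathcal O(N)$, because $\log(\max\varrho/\min\varrho)\lesssim N$. One bucket array, allocated during the setup, therefore allows the grouping in linear time.

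If a spring moves from $Q$ to $Q'$, we claim that

$$\sum_{\text{moved springs}}c\,(x_Q-x_{Q'})^2\le\tfrac12S_j(x).\tag{12}$$

Since $x_Q^2\le\varrho(Q)S_j(x)$, the springs removed first contribute at most $S_j(x)/4$. For the others, both $c\varrho(Q)$ and $c\varrho(Q')$ are at most $2\varepsilon_0/K$.

For an edge $a$ of $\mathcal S_j$, let $r_a$ be its resistance, $\Delta_a$ the increment of $x$, and $\varrho_a$ the value of $\varrho$ at its lower end. Along the path $\pi$ from $Q$ to $Q'$, comparison with an integral gives $\sum_{a\in\pi}r_a\varrho_a^{-1/2}\le2\varrho(Q)^{1/2}+2\varrho(Q')^{1/2}$. By the Cauchy–Schwarz inequality,

$$c\,(x_Q-x_{Q'})^2\le4\,(2\varepsilon_0/K)^{1/2}\sum_{a\in\pi}(c\varrho_a)^{1/2}\,\Delta_a^2/r_a.$$

Fix $a$. In each class, the springs below $a$ are consecutive. Hence, only two full groups and the incomplete group can use $a$, that is, at most $3K$ springs. They satisfy $c\varrho_a\le2\varepsilon_0/K$, so the sum over the classes is geometric. The total contribution is at most $C\varepsilon_0S_j(x)$ with an absolute constant $C$. This proves (12) for $\varepsilon_0:=1/(4C)$.

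Convexity gives $2\phi(x_{Q'}/2)\le\phi(x_Q)+c\,(x_Q-x_{Q'})^2/2$, and likewise with $Q$ and $Q'$ interchanged. Passing from $F(x)$ to $2F(x/2)$ halves the term $\frac12B_j(x)$. By (12) and $S_j\le B_j$, the problems before and after the move are therefore related by $\sim_2$.

Finally, apply Lemma 4 to the sum of each full group. The positive values of its second derivative occupy at most $p+1$ classes, and only one interval is split. Hence, at most $p+2$ springs remain. The growth bounds hold because each group is placed at the node of one of its members. ∎

The last ingredient is Nesterov's accelerated method with inexact steps; see [SLB11] for related estimates. Appendix A proves the version needed here.

**Lemma 6 (acceleration).** *Let $B\le\widehat B\le\kappa B$ be positive definite quadratic forms, and let $F=\frac12B+\Phi$ with $\Phi$ convex and finite. Set $\tau:=\kappa^{-1/2}$ and $x^0:=z^0:=0$. For $i=0,1,\dots$, define*

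$$y^i:=\frac{x^i+\tau z^i}{1+\tau},\qquad M_i(x):=F(x)+\tfrac12(\widehat B-B)(x-y^i).$$

*Choose $x^{i+1}$ with*

$$M_i(x^{i+1})-\min M_i\le\frac1{192\kappa}\big[M_i(x^i)-\min M_i\big],\tag{13}$$

*and set $z^{i+1}:=x^i+(x^{i+1}-x^i)/\tau$. Then $x:=x^{\lceil3/\tau\rceil}$ satisfies*

$$F(x)-\min F\le\tfrac12\big[F(0)-\min F\big].\tag{14}$$

**Algorithm A (recursive solver).** Given a level-$j$ problem $F$, compute $\mathtt{solve}(j,F)$ as follows. If $j=J$, minimize the scalar function $F$ exactly. Otherwise, run the iteration of Lemma 6 with $B=B_j$ and $\widehat B=\sigma(W_j+B_{j+1})$, and obtain each $x^{i+1}$ by these steps:

(i) **Eliminate:** Minimize $M_i/\sigma$ over the nodes of $V_j\setminus V_{j+1}$ by applying (10) along the forest. This gives a level-$(j+1)$ problem $G$. Set $\xi:=x^i|_{V_{j+1}}$.

(ii) **Correct:** Repeat (a)–(b) exactly $\lceil128\log(192\kappa)\rceil$ times.

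  (a) Apply Lemma 4 to all node functions of $G(\xi+\cdot)-G(\xi)$. If $d\ge3$, then apply Lemma 5. Call the result $\widetilde G$.

  (b) Replace $\xi$ by $\xi+\frac18\,\mathtt{solve}(j+1,\widetilde G)$.

(iii) **Substitute:** Extend $\xi$ to $x^{i+1}$ by the minimizing values from (i).

**Proof of Theorem 1.** We show that Algorithm A achieves (14), bound its cost, and then define $\Psi$.

**Step 1 (accuracy).** The estimate (14) holds for $j=J$. Suppose that it holds on level $j+1$. In (ii), we have $\widetilde G\sim_8G(\xi+\cdot)-G(\xi)$. By (11), each repetition reduces $G(\xi)-\min G$ by the factor $1-1/128$. Initially, $\sigma G(\xi)\le M_i(x^i)$, and $\sigma\min G=\min M_i$. This gives (13), and Lemma 6 proves (14) on level $j$.

**Step 2 (number of springs).** Constants in this step may depend on $p$. We consider level-$0$ problems with $\mathcal O(1)$ springs per node, for which all positive values of $\varphi_Q''$ are comparable to $H_Q^{d-2}$. Every level-$j$ problem passed to $\mathtt{solve}$ then satisfies

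$$\varphi_Q''\le C^{j+1}H_Q^{d-2},\qquad\varphi_Q\text{ has at most }C^{j+1}\text{ springs}.\tag{15}$$

Indeed, the eliminated trees have bounded size. By (10), each forest edge at $Q$ adds at most $1/r\le H_Q^{d-2}$ to $\varphi_Q''$. Lemmas 4 and 5 increase both quantities by at most a fixed factor. This proves (15) by induction.

Let $P_j$ be the largest total number of springs in these problems. We claim that

$$P_j\lesssim(j+1)N_j.\tag{16}$$

If $A_Q\ge0$ and $\sum_{Q\in V_j}A_Q\le C^{j+1}N$, then $\log_+A_Q\le\log A+A_Q/A$ with $A:=C^{j+1}N/N_j$. Together with (H3), this gives

$$\sum_{Q\in V_j}\big(j+1+\log_+A_Q\big)\lesssim(j+1)N_j.\tag{17}$$

Let $d=2$. Let $A_Q$ be the reciprocal of the smallest positive value of $\varphi_Q''$, or $0$ if there is none. This quantity is subadditive under sums and does not grow under thinning. It is multiplied by $\sigma$ in the scaling of (i), and grows by at most $r$ in (10). Thus one level changes $\sum_QA_Q$ to at most $\sigma\sum_QA_Q+\sum_{Q\in\mathcal S}r_Q$. By (H4), the sum on level $j$ is at most $C^{j+1}N$. By Lemma 4 and (15), the node $Q$ carries $\mathcal O(j+1+\log_+A_Q)$ springs. Hence, (17) proves (16).

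Let $d\ge3$, and set $A_Q:=H_Q^{d-2}\varrho(Q)$. Immediately to the left of the breakpoint of a spring that is not weak, we have $\varphi_Q''>\varepsilon_0/(K\varrho(Q))$. By Lemma 4 and the bound on $\varphi_Q''$, only $\mathcal O(j+1+\log_+A_Q)$ such springs remain at $Q$ after thinning. Thus (H4), (17), and Lemma 5 yield

$$P_j\le C(j+1)N_j+(p+2)\,2^{-p}P_{j-1}.$$

For large $p$, we have $(p+2)2^{-p}\le\frac12(4/7)^p$, and (16) follows by induction.

**Step 3 (cost).** By (15), sorting at the nodes costs $\mathcal O(j+1)$ per spring. Apart from its recursive calls, a call on level $j$ therefore costs $\mathcal O((j+1)^2N_j)$. By (H2), it makes at most

$$\lceil3\kappa^{1/2}\rceil\,\lceil128\log(192\kappa)\rceil\le C'p^2(3/2)^p$$

recursive calls, where $C'$ is independent of $p$. Fix $p$ so large that this number is at most $\frac12(7/4)^p$. The total cost is then bounded by a constant times $N\sum_j(j+1)^22^{-j}\lesssim N$.

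**Step 4 (definition of $\Psi$).** Given $v\in\mathcal K_H$, consider

$$\mathcal M(w,x):=E'(v)w+\tfrac12B_0(x)+\tfrac12\sum_zh_z^{d-2}(w(z)-x_{Q_z})^2\qquad\text{for }w\in\mathcal K_H-v.$$

The minimization over $w$ decouples. A vertex on $\Gamma$ contributes $\frac12h_z^{d-2}x_{Q_z}^2$. Every other vertex contributes an affine function and, if $\chi_z>-\infty$, one spring of stiffness $h_z^{d-2}$. Only boundedly many vertices share a cube $Q_z$. Hence, $F(x):=\min_w\mathcal M(w,x)$ is a level-$0$ problem as in Step 2, and $F(0)\le0$.

Let $x:=\mathtt{solve}(0,F)$, let $w$ be the associated minimizer, and set $G:=\min_{x'}\mathcal M(\cdot,x')$. Then (14) gives $G(w)\le F(x)\le\frac12\min G$.

Extend $G$ and $E(v+\cdot)-E(v)$ by $+\infty$ outside the convex set $\mathcal K_H-v$, which contains $0$. By (2) and (H1), these two functions are related by $\sim_\nu$ with a uniform $\nu$. By (11), the iterate $\Psi(v):=v+w/\nu\in\mathcal K_H$ satisfies (1) with $q_{\rm alg}=1-1/(2\nu^2)$. ∎

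## 5. AFEM for the obstacle problem

Let $d\in\{2,3\}$, $\Gamma=\partial\Omega$, $f\in L^2(\Omega)$, and $\chi\in H^2(\Omega)$. Suppose that $\chi$ is nonpositive and affine on each boundary face of an initial mesh $\mathcal T_0$. Let $u^\star$ minimize

$$E(v):=\tfrac12\|\nabla v\|^2-(f,v)\quad\text{over}\quad\{v\in H^1_0(\Omega):v\ge\chi\}.$$

We use newest-vertex bisection with admissible $\mathcal T_0$ and set $\chi_z:=\chi(z)$. Two standard facts are needed [BDD04, Ste08, CKNS08]. The overlay of two meshes $\mathcal T,\mathcal T'$ has at most $\#\mathcal T+\#\mathcal T'-\#\mathcal T_0$ elements. Successive refinement of marked sets $\mathcal M_{\ell'}$ satisfies $\#\mathcal T_\ell-\#\mathcal T_0\lesssim\sum_{\ell'<\ell}\#\mathcal M_{\ell'}$.

With $h_T:=|T|^{1/d}$, define

$$\operatorname{osc}_H(T):=h_T\|D^2\chi\|_{L^2(T)},\qquad\eta_H(T,v)^2:=h_T^2\|f\|_{L^2(T)}^2+h_T\|[\![\partial_nv]\!]\|^2_{L^2(\partial T\cap\Omega)}+\operatorname{osc}_H(T)^2.$$

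For sets of elements, the squares are summed. We abbreviate $\eta_H(v):=\eta_H(\mathcal T_H,v)$ and $\eta_H^\star:=\eta_H(u_H^\star)$. For any refinement $\mathcal T_h$ of $\mathcal T_H$, this residual estimator satisfies stability and reduction [CKNS08, CFPP14]:

**(A1)** $\ |\eta_h(\mathcal U,v_h)-\eta_H(\mathcal U,v_H)|\lesssim\|\nabla(v_h-v_H)\|$ for all $\mathcal U\subseteq\mathcal T_H\cap\mathcal T_h$.

**(A2)** $\ \eta_h(\mathcal T_h\setminus\mathcal T_H,v_H)\le2^{-1/(2d)}\,\eta_H(\mathcal T_H\setminus\mathcal T_h,v_H)$.

Let $I_H$ denote nodal interpolation. Note that the sets $\mathcal K_H$ need not be nested.

**Algorithm B (AFEM).** Given $0<\theta\le1$, $C_{\rm mark}\ge1$, $\lambda>0$, and $u_0^0\in\mathcal K_0$, perform the following steps for $\ell=0,1,\dots$

(i) **Solve & estimate:** For $k=1,2,\dots$, compute $u_\ell^k:=\Psi(u_\ell^{k-1})$ and its indicators until

$$E(u_\ell^{k-1})-E(u_\ell^k)\le\lambda^2\eta_\ell(u_\ell^k)^2.\tag{18}$$

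Denote the final index by $\underline k$ and the final iterate by $u_\ell$.

(ii) **Mark:** Choose $\mathcal M_\ell\subseteq\mathcal T_\ell$ with $\theta\,\eta_\ell(u_\ell)^2\le\eta_\ell(\mathcal M_\ell,u_\ell)^2$, of minimal cardinality up to the factor $C_{\rm mark}$.

(iii) **Refine:** Set $\mathcal T_{\ell+1}:=\mathtt{refine}(\mathcal T_\ell,\mathcal M_\ell)$ and $u_{\ell+1}^0:=u_\ell+I_{\ell+1}\chi-I_\ell\chi\in\mathcal K_{\ell+1}$.

Let $|\ell,k|$ number the iterates in their order of computation, and define the quasi-error

$$\mathrm H_\ell^k:=\big[E(u_\ell^k)-E(u_\ell^\star)\big]^{1/2}+\eta_\ell(u_\ell^k).$$

As usual, evaluating the data and their integrals on one element has unit cost. Marking and refinement then have linear cost; see [BFMPS]. By Theorem 1, the number of operations needed to obtain $u_\ell^k$ satisfies

$$\mathtt{cost}(\ell,k)\lesssim\sum_{|\ell',k'|\le|\ell,k|}\#\mathcal T_{\ell'}.\tag{19}$$

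**Theorem 7 (full R-linear convergence).** *For all parameters of Algorithm B, there are $C_{\rm lin}>0$ and $0<q_{\rm lin}<1$, depending only on $\Omega$, $\mathcal T_0$, $\theta$, and $\lambda$, such that*

$$\|\nabla(u^\star-u_\ell^k)\|\lesssim\mathrm H_\ell^k\le C_{\rm lin}\,q_{\rm lin}^{|\ell,k|-|\ell',k'|}\,\mathrm H_{\ell'}^{k'}\quad\text{whenever }|\ell',k'|\le|\ell,k|.$$

**Theorem 8 (optimal complexity).** *Let $\theta$ and $\lambda$ be sufficiently small, depending only on $\Omega$ and $\mathcal T_0$. Suppose that $0<s\le1/d$ and*

$$\sup_{n\in\mathbb N_0}\ (n+1)^s\min_{\#\mathcal T_H-\#\mathcal T_0\le n}\ \min_{v\in\mathcal X_H}\|\nabla(u^\star-v)\|<\infty.\tag{20}$$

*Then $\sup_{\ell,k}\mathtt{cost}(\ell,k)^s\,\mathrm H_\ell^k<\infty$. In particular, Algorithm B reaches an $H^1$ error $\varepsilon$ in $\mathcal O(\varepsilon^{-1/s})$ operations.*

The comparison in (20) is with *unconstrained* best approximation on the best bisection meshes, and $1/d$ is the generic maximal rate of lowest-order elements. We do not try to remove the restriction on $\theta$; see [DS26] for recent work on that question.

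The proofs need two lemmas. The first adapts arguments for affine obstacles from [BCH07, CH15].

**Lemma 9 (discrete reliability).** *Let $\mathcal T_h$ refine $\mathcal T_H$, and let $\mathcal R\subseteq\mathcal T_H$ consist of all elements that touch a refined element. With $e:=u_h^\star-u_H^\star$ and $o:=\operatorname{osc}_H(\mathcal T_H\setminus\mathcal T_h)$, it holds that*

$$\|\nabla e\|\lesssim\eta_H(\mathcal R,u_H^\star),\qquad\eta_h^\star\lesssim\eta_H^\star,\tag{21}$$

$$\tfrac12\|\nabla e\|^2-C\eta_H^\star\,o\le E(u_H^\star)-E(u_h^\star)\le C(\eta_H^\star)^2.\tag{22}$$

**Proof.** Write $\operatorname{Res}(v;w):=(f,w)-(\nabla v,\nabla w)$ and $\eta_{\mathcal R}:=\eta_H(\mathcal R,u_H^\star)\ge o$. For $v\in\mathcal X_H$ and $w\in H^1_0(\Omega)$, integration by parts gives

$$|\operatorname{Res}(v;w)|\lesssim\sum_{T\in\mathcal T_H}\eta_H(T,v)\big(h_T^{-1}\|w\|_{L^2(T)}+\|\nabla w\|_{L^2(T)}\big).\tag{23}$$

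The function $g:=I_h\chi-I_H\chi\in\mathcal X_h$ vanishes on unrefined elements. Interpolation estimates and (23) yield

$$\|\nabla g\|\lesssim o,\qquad|\operatorname{Res}(v;g)|\lesssim\eta_H(\mathcal R,v)\,o.\tag{24}$$

Set $y_H:=u_H^\star-I_H\chi\ge0$, $y_h:=u_h^\star-I_h\chi\ge0$, and $w:=y_h-y_H=e-g$. Define $w_H\in\mathcal X_H$ at interior vertices $z$ as follows. If no element at $z$ is refined, set $w_H(z):=w(z)$. Otherwise, take the mean of $w$ over the patch $\omega_z$. Then $w=w_H$ outside $\mathcal R$, so (23) and the Poincaré inequality give $|\operatorname{Res}(u_H^\star;w-w_H)|\lesssim\eta_{\mathcal R}\|\nabla w\|$.

The numbers $\operatorname{Res}(u_H^\star;\psi_z)$ are nonpositive and vanish unless $y_H(z)=0$. Consider a vertex with $y_H(z)=0$. If its patch is unrefined, then $w_H(z)\ge0$. Otherwise, $w_H(z)\ge-\max_{\omega_z}y_H$.

Let $\eta_z$ be the estimator of $u_H^\star$ on this patch. The gradient jumps of $u_H^\star$ and $I_H\chi$ show that $y_H$ differs on $\omega_z$ by $\mathcal O(h_z^{1-d/2}\eta_z)$ from an affine function vanishing at $z$. Since $y_H\ge0$ on a ball of radius $\simeq h_z$ around $z$, that affine function obeys the same bound. Hence, $\max_{\omega_z}y_H\lesssim h_z^{1-d/2}\eta_z$. Moreover, $|\operatorname{Res}(u_H^\star;\psi_z)|\lesssim h_z^{d/2-1}\eta_z$ by (23). Summation gives $\operatorname{Res}(u_H^\star;w_H)\le C\eta_{\mathcal R}^2$, and thus

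$$\operatorname{Res}(u_H^\star;e)\le C\eta_{\mathcal R}\big(\eta_{\mathcal R}+\|\nabla e\|\big).$$

Since $u_H^\star+g\in\mathcal K_h$, the variational inequality for $u_h^\star$ and (24) yield

$$\operatorname{Res}(u_h^\star;e)\ge\operatorname{Res}(u_h^\star;g)\ge-C\big(\eta_{\mathcal R}+\|\nabla e\|\big)\,o.$$

The difference of the two left-hand sides equals $\|\nabla e\|^2$. This proves the first bound in (21), and (A1)–(A2) give the second. Finally, (22) follows from

$$E(u_H^\star)-E(u_h^\star)=\operatorname{Res}(u_H^\star;e)-\tfrac12\|\nabla e\|^2=\operatorname{Res}(u_h^\star;e)+\tfrac12\|\nabla e\|^2.\qquad∎$$

The second lemma combines Falk's argument [Fal74] with the interpolation of [CN00]. It is proved in Appendix A.

**Lemma 10 (a priori estimate).** *Every mesh $\mathcal T_H$ satisfies*

$$\|\nabla(u^\star-u_H^\star)\|+\eta_H^\star\lesssim\min_{v\in\mathcal X_H}\|\nabla(u^\star-v)\|+\max_{T\in\mathcal T_H}h_T\,\big(\|f\|+\|D^2\chi\|\big).$$

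We also use the tail summability criterion of [BFMPS], with exponent $1/2$. Suppose that nonnegative sequences satisfy, with $q<1$ and for all $\ell,n\ge0$,

$$a_{\ell+1}\le qa_\ell+Cb_\ell,\qquad b_{\ell+n}\le Ca_\ell,\qquad\sum_{\ell'=\ell}^{\ell+n}b_{\ell'}^2\le C(n+1)^{1/2}a_\ell^2.\tag{25}$$

Then $(a_\ell)$ converges R-linearly, that is, $a_{\ell+n}\lesssim q_0^na_\ell$ for some $q_0<1$. Moreover, R-linear convergence is equivalent to $\sum_{\ell'>\ell}a_{\ell'}\lesssim a_\ell$ for all $\ell$.

**Proof of Theorem 7.** Let $\zeta_\ell^k:=[E(u_\ell^k)-E(u_\ell^\star)]^{1/2}$ and $\zeta_\ell:=\zeta_\ell^{\underline k}$. Strong convexity gives $\|\nabla(u_\ell^\star-u_\ell^k)\|\le\sqrt2\,\zeta_\ell^k$. Applying (21) and Lemma 10 to uniform refinements shows $\|\nabla(u^\star-u_\ell^\star)\|\lesssim\eta_\ell^\star$. Together with (A1), this proves the first inequality.

**Step 1 (relaxed quasi-orthogonality).** Set $o_\ell:=\operatorname{osc}_\ell(\mathcal T_\ell\setminus\mathcal T_{\ell+1})$. With $C$ from (22), define

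$$b_\ell^2:=E(u_\ell^\star)-E(u_{\ell+1}^\star)+(C+1)\,\eta_\ell^\star o_\ell\ \ge\ \tfrac12\|\nabla(u_{\ell+1}^\star-u_\ell^\star)\|^2+\eta_\ell^\star o_\ell.$$

Lemma 9 yields $b_{\ell+n}\lesssim\eta_\ell^\star$. Bisection reduces the oscillation on refined elements by a fixed factor, so that $\sum_{\ell'\ge\ell}o_{\ell'}^2\lesssim(\eta_\ell^\star)^2$. Telescoping the energies, Lemma 9, and the Cauchy–Schwarz inequality give

$$\sum_{\ell'=\ell}^{\ell+n}b_{\ell'}^2\lesssim(n+1)^{1/2}(\eta_\ell^\star)^2.$$

**Step 2 (summability with respect to $\ell$).** By (24) and (A1), $E(u_{\ell+1}^0)-E(u_\ell)\le C(\eta_\ell^\star+\zeta_\ell)\,o_\ell$. Since $o_\ell^2\le\eta_\ell^\star o_\ell\le b_\ell^2$, this shows $\zeta_{\ell+1}^0\le\zeta_\ell+Cb_\ell$. At least one solver step is taken, and hence

$$\zeta_{\ell+1}\le q_{\rm alg}^{1/2}\zeta_\ell+Cb_\ell.$$

Marking and (A1)–(A2) give, with $q_\theta^2:=1-(1-2^{-1/d})\theta$,

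$$\eta_{\ell+1}(u_{\ell+1})\le q_\theta\eta_\ell(u_\ell)+C\|\nabla(u_{\ell+1}-u_\ell)\|\le q_\theta\eta_\ell(u_\ell)+C'(\zeta_\ell+b_\ell).$$

For small $\gamma>0$, the sequence $a_\ell:=\zeta_\ell+\gamma\eta_\ell(u_\ell)\simeq\mathrm H_\ell^{\underline k}\gtrsim\eta_\ell^\star$ therefore satisfies (25). If the solver loop does not terminate on some level, set $a_\ell=b_\ell=0$ from that level on. We conclude that $\sum_{\ell'>\ell}a_{\ell'}\lesssim a_\ell$. The same estimates show $\mathrm H_{\ell+1}^0\lesssim a_\ell$.

**Step 3 (summability with respect to $\ell$ and $k$).** If (18) fails, then $\mathrm H_\ell^k\lesssim\zeta_\ell^{k-1}$. At the final step, (A1) gives $\mathrm H_\ell^{\underline k}\lesssim\mathrm H_\ell^{\underline k-1}$. By (1), it follows that $\mathrm H_\ell^{k'}\lesssim q_{\rm alg}^{(k'-k)/2}\mathrm H_\ell^k$ for $k\le k'$. With Step 2, we obtain

$$\sum_{|\ell',k'|>|\ell,k|}\mathrm H_{\ell'}^{k'}\lesssim\mathrm H_\ell^k+\sum_{\ell'>\ell}\mathrm H_{\ell'}^0\lesssim\mathrm H_\ell^k+a_\ell\lesssim\mathrm H_\ell^k.$$

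This is equivalent to full R-linear convergence. ∎

**Proof of Theorem 8.** We follow the comparison argument of [Ste07, GHPS21]. It suffices to consider $\mathrm H_\ell^k>0$. By Theorem 7, all earlier quasi-errors are then positive.

By (1) and (18), $\zeta_\ell\lesssim\lambda\eta_\ell(u_\ell)$. For small $\lambda$, (A1) yields

$$\mathrm H_\ell^{\underline k}\simeq\eta_\ell(u_\ell)\simeq\eta_\ell^\star,\qquad|\eta_\ell(\mathcal U,u_\ell)-\eta_\ell(\mathcal U,u_\ell^\star)|\lesssim\lambda\eta_\ell^\star\quad\text{for all }\mathcal U\subseteq\mathcal T_\ell.\tag{26}$$

Overlay the meshes from (20) with uniform meshes of comparable cardinality. Since $s\le1/d$, Lemma 10 shows that an estimator value of at most $\varepsilon$ is attained with $\mathcal O(\varepsilon^{-1/s})$ additional elements.

Take $\varepsilon=c\,\eta_\ell^\star$, and let $\mathcal T_h$ be the overlay of such a mesh with $\mathcal T_\ell$. For small $c>0$, (21) gives $\eta_h^\star\le\eta_\ell^\star/2$. By (A1) and (21), the associated set $\mathcal R$ satisfies

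$$\eta_\ell^\star\le C\eta_\ell(\mathcal R,u_\ell^\star),\qquad\#\mathcal R\lesssim(\eta_\ell^\star)^{-1/s},$$

where $C$ depends only on $\Omega$ and $\mathcal T_0$. By (26), $\mathcal R$ satisfies the marking criterion if $\theta$ and $\lambda$ are small. Hence, $\#\mathcal M_\ell\lesssim(\mathrm H_\ell^{\underline k})^{-1/s}$.

The closure estimate, Theorem 7, and the geometric series give $\#\mathcal T_\ell\lesssim(\mathrm H_\ell^k)^{-1/s}$, where $\#\mathcal T_0$ is absorbed by $\mathrm H_\ell^k\lesssim\mathrm H_0^0$. Inserting this into (19) and summing a second geometric series, we obtain $\mathtt{cost}(\ell,k)\lesssim(\mathrm H_\ell^k)^{-1/s}$. ∎

## Appendix A. Proofs of Lemma 6 and Lemma 10

**Proof of Lemma 6.** Write $|x|^2:=\widehat B(x)$, and let $x^\star$ minimize $F$. In this norm, $F$ is $\tau^2$-strongly convex, $M_i$ is $1$-strongly convex, and

$$F\le M_i\le F+\tfrac{1-\tau^2}2|\cdot-y^i|^2.$$

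Set $\mathcal L_i:=F(x^i)-F(x^\star)+\frac{\tau^2}2|z^i-x^\star|^2$ and $\bar x:=(1-\tau)x^i+\tau x^\star$. Then

$$\bar x-y^i=\tau\Big[\frac{x^\star-z^i}{1+\tau}+\frac{\tau(x^\star-x^i)}{1+\tau}\Big],\qquad\bar x-x^{i+1}=\tau(x^\star-z^{i+1}).$$

Convexity of $|\cdot|^2$ and strong convexity of $F$ give

$$\tfrac{1-\tau^2}2|\bar x-y^i|^2\le\tfrac{\tau^2(1-\tau)}2\big(|z^i-x^\star|^2+\tau|x^i-x^\star|^2\big),$$

$$F(\bar x)\le(1-\tau)F(x^i)+\tau F(x^\star)-\tfrac{\tau^3(1-\tau)}2|x^i-x^\star|^2.$$

Hence, the minimizer $\widehat x$ of $M_i$ satisfies

$$M_i(\widehat x)-F(x^\star)+\tfrac12|\bar x-\widehat x|^2\le M_i(\bar x)-F(x^\star)\le(1-\tau)\mathcal L_i.$$

Since $\frac12|x^i-y^i|^2\le\frac{\tau^2}2|x^i-z^i|^2\le2\mathcal L_i$, we have $M_i(x^i)-M_i(\widehat x)\le3\mathcal L_i$. Thus (13) gives $\epsilon:=M_i(x^{i+1})-M_i(\widehat x)\le\tau^2\mathcal L_i/64$. With $|x^{i+1}-\widehat x|^2\le2\epsilon$ and $|\bar x-\widehat x|^2\le2\mathcal L_i$, we obtain

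$$\mathcal L_{i+1}\le(1-\tau)\mathcal L_i+2\epsilon+2(\epsilon\mathcal L_i)^{1/2}\le(1-\tau/2)\mathcal L_i.$$

The claim follows from $\mathcal L_0\le2[F(0)-F(x^\star)]$ and $e^{-3/2}<1/4$. ∎

**Proof of Lemma 10.** Denote the right-hand side by $\Theta$, and set $\Lambda:=-\Delta u^\star-f$. The Lewy–Stampacchia inequality and complementarity [Rod87] state that $0\le\Lambda\le(-\Delta\chi-f)_+$ and $(\Lambda,u^\star-\chi)=0$. Efficiency of the residual estimator for the Poisson equation $-\Delta u^\star=f+\Lambda$ therefore gives

$$\eta_H(v)\lesssim\|\nabla(u^\star-v)\|+\Theta\quad\text{for all }v\in\mathcal X_H.\tag{27}$$

Let $h$ be the local mesh size. The Scott–Zhang interpolant $w_H$ of $u^\star$ satisfies $\|h^{-1}(u^\star-w_H)\|+\|\nabla(u^\star-w_H)\|\lesssim\Theta$.

For each interior vertex $z$, let $\langle\cdot\rangle_z$ be the mean over a ball in $\omega_z$ with center $z$ and radius $\simeq h_z$. Define $v_H\in\mathcal K_H$ by $v_H(z):=\chi(z)+\langle u^\star-\chi\rangle_z$. Then

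$$v_H(z)-w_H(z)=\langle u^\star-w_H\rangle_z+\big[\langle w_H\rangle_z-w_H(z)\big]-\big[\langle\chi\rangle_z-\chi(z)\big].$$

The brackets vanish for affine functions. They are therefore controlled by the gradient jumps of $w_H$ and by $D^2\chi$, respectively. Scaling and (27) give $\|h^{-1}(u^\star-v_H)\|+\|\nabla(u^\star-v_H)\|\lesssim\Theta$.

With $e:=u^\star-u_H^\star$, the discrete variational inequality and $u_H^\star\ge I_H\chi$ yield

$$(\nabla e,\nabla(v_H-u_H^\star))\le(\Lambda,v_H-u_H^\star)\le(\Lambda,v_H-u^\star)+(\Lambda,\chi-I_H\chi)\lesssim\Theta^2.$$

Hence, $\|\nabla e\|^2\lesssim\Theta\|\nabla e\|+\Theta^2$. Together with (27), this concludes the proof. ∎
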